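\documentclass[12pt]{amsart}
\usepackage{amssymb,times,fullpage}

\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\newtheorem{cor}{Corollary}

\theoremstyle{remark}
\newtheorem{rem}{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}

\title[A rational threefold diffeomorphic to a canonically polarized one]{Chern numbers and a rational threefold diffeomorphic to a canonically polarized one}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct a simply connected smooth six-manifold that underlies both a rational projective threefold and a
projective threefold with ample canonical bundle. The two threefolds are hypersurfaces in the square of a rational
surface with two fibrations. An isometry of the cohomology of this surface interchanges the two fiber classes, and
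turns the Chern classes of the tangent bundle into those of the cotangent bundle. We calculate the effect of this
change on the Chern numbers of the hypersurfaces. As a consequence, a rational variety of dimension $d$ can be
diffeomorphic to a canonically polarized variety if and only if $d\geq 3$. The result is new in every odd dimension $d\geq 3$.
\end{abstract}

\maketitle

\section{Introduction}\label{s:intro}

The subject of this paper is a pair of sequences of smooth hypersurfaces
$$
X_n \ , \ R_n \ \subset \ \Sigma\times\Sigma \ , \qquad n\geq 2 \ ,
$$
where $\Sigma$ is a certain rational surface with $K^2=-2$. As algebraic varieties the two sequences lie at opposite
ends of the classification of threefolds: $R_n$ is rational, and $X_n$ is canonically polarized, meaning that its
canonical bundle is ample. As smooth manifolds they differ only in their third Betti numbers. For $n=10$ this
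difference disappears, and our main result, Theorem~\ref{t:main}, is that \emph{$X_{10}$ and $R_{10}$ are diffeomorphic}.

We first explain the problem that this solves, and then the construction.

\subsection{Rationality and the underlying smooth manifold}

A complex surface diffeomorphic to a rational surface is itself rational; see Friedman and Qin~\cite{FQ}. Does the
smooth structure of a rational variety of higher dimension at least prevent it from being of general type?

In even dimensions it does not. Catanese and LeBrun~\cite{CL} showed that Barlow's surface~\cite{Barlow} has
deformations with ample canonical bundle, and that the $k$th power of such a surface is diffeomorphic to the $k$th
power of a del Pezzo surface for all $k\geq 2$. Further even-dimensional examples are due to R\u{a}sdeaconu and
\c{S}uvaina~\cite{RS}.

To reach odd dimensions by this method one has to multiply by a curve. If the curve is $\PP^1$, then one obtains
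diffeomorphic threefolds of which only one is rational, but both are uniruled; compare Ruan~\cite{Ruan}.
R\u{a}sdeaconu~\cite{Ras} used curves of positive genus, and found many pairs of diffeomorphic threefolds with
different Kodaira dimensions, including $-\infty$ and $3$. These threefolds have infinite fundamental groups, so none of
them is rational. The lack of odd-dimensional analogues of the Catanese--LeBrun examples was pointed out again in the
recent paper of Li~\cite{Li}. To our knowledge it has remained open whether a rational threefold, or indeed any simply
connected uniruled threefold, can be diffeomorphic to a threefold of general type, even a non-minimal one.

The pair $X_{10}$, $R_{10}$ answers this question, with a canonical bundle that is ample rather than just big. It also
settles the question in all remaining dimensions: by Theorem~\ref{t:all}, a rational variety and a canonically
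polarized variety of dimension $d$ can be diffeomorphic precisely when $d\geq 3$.

\subsection{Tangent and cotangent bundles}

Borel and Hirzebruch~\cite{BH} noticed that a flag manifold can carry two projective structures with different Chern
numbers. Following Hirzebruch~\cite{H05}, Kotschick and Terzi\'c~\cite{KT} studied this phenomenon for the
projectivizations of the tangent and cotangent bundles of $\C P^{n+1}$. Passing from one to the other changes the signs
of some of the Chern roots. The cohomology ring and the real characteristic classes do not see these signs, whereas the
Chern numbers do.

A similar change of signs occurs in the ambient variety of our hypersurfaces. The surface $\Sigma$ has a fibration by rational curves
and a fibration by curves of genus two. Since $K^2=-2$, the reflection $s$ in the canonical class is an isometry of
$H^2(\Sigma;\Z)$. It takes $c(T\Sigma)$ to $c(T^*\Sigma)$, and it interchanges the two fiber classes. The
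cohomology classes of $X_n$ and $R_n$ in $\Sigma\times\Sigma$ correspond to each other under $s\otimes s$. Hence the
Chern numbers of $R_n$ are obtained from those of $X_n$ by replacing the tangent bundle of $\Sigma\times\Sigma$ by the
cotangent bundle in the adjunction formula.

Each Chern number then has a part that is even under this replacement, and a part that is odd. Unlike in~\cite{KT},
the Euler number has an odd part too, and this is the only obstruction to a diffeomorphism. The contributions of the
two factors of $\Sigma\times\Sigma$ to the odd part have opposite signs, and they cancel for $n=10$.
Figure~\ref{table} lists the resulting invariants.

\begin{figure}
\begin{tabular}{|l|c|c|} \hline
{\rule[-3mm]{0mm}{8mm}} & canonically polarized structure $X_{10}$ & rational structure $R_{10}$ \\ \hline\hline
{\rule[-3mm]{0mm}{8mm}$c_1^3$} & $-132$ & $1596$ \\ \hline
{\rule[-3mm]{0mm}{8mm}$c_1c_2$} & $-552$ & $24$ \\ \hline
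{\rule[-3mm]{0mm}{8mm}$c_3$} & $-508$ & $-508$ \\ \hline
{\rule[-3mm]{0mm}{8mm}$h^{1,1}=b_2$} & $65$ & $65$ \\ \hline
{\rule[-3mm]{0mm}{8mm}$h^{3,0}$} & $24$ & $0$ \\ \hline
{\rule[-3mm]{0mm}{8mm}$h^{2,1}$} & $296$ & $320$ \\ \hline
\end{tabular}
\caption{Chern and Hodge numbers of the two projective structures}\label{table}
\end{figure}

Our hypersurfaces are fiber products of two rational surfaces over $\PP^1$, a construction that Schoen~\cite{Schoen}
introduced for elliptic surfaces. The strategy of producing diffeomorphic threefolds by matching the invariants in the
classification of six-manifolds goes back to the work of Libgober and Wood~\cite{LW} on complete intersections.

\subsection{Einstein metrics}

By the theorem of Aubin and Yau~\cite{Aubin,Yau}, $X_{10}$ has a K\"ahler--Einstein metric of negative scalar
curvature. Thus such a metric exists, for a different complex structure, on the manifold underlying a rational
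threefold. The rational varieties in~\cite{CL,RS} are Fano, and carry Einstein metrics of positive scalar curvature.
Ours are not Fano, and we do not obtain Einstein metrics of both signs.

\subsection*{Outline of the paper}

Section~\ref{s:surface} contains the construction of $\Sigma$ and of two pencils on it. In Section~\ref{s:fiber} we
determine the topological invariants of a fiber product of two surfaces; this section does not depend on the previous
one. The threefolds $X_n$ and $R_n$ are defined and compared in Section~\ref{s:three}. In Section~\ref{s:Chern} we
compute their Chern numbers and prove the two theorems mentioned above. Section~\ref{s:final} has some comments on the
construction and its limits.

All varieties are smooth and projective over $\C$. Homology and cohomology have integer coefficients unless stated
otherwise, and we use the same symbol for a divisor and its cohomology class. We write $e$ for the Euler number and
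$\sigma$ for the signature.

\section{The geometry of $\Sigma$}\label{s:surface}

\subsection{A rational surface with two fibrations}

Let $\ell$ and $m$ be the classes of the two rulings of $Q=\PP^1\times\PP^1$. Fix two points $q_1,q_2\in Q$ that do
not lie on a common line of either ruling, and let $\ell_i\in|\ell|$ and $m_i\in|m|$ be the lines through $q_i$. Fix
also two distinct smooth curves $T_1,T_2\in|\ell+m|$, each passing through both $q_1$ and $q_2$. As $T_1\cdot T_2=2$,
they meet transversally at these two points. They are also transverse to all lines of the two rulings.

\begin{lem}\label{l:branch}
There is a smooth curve $B\in|4\ell+2m|$ that is tangent to $T_1$ at $q_1$ and to $T_2$ at $q_2$.
\end{lem}
\begin{proof}
Consider the linear system of those curves in $|4\ell+2m|$ that have intersection multiplicity at least $2$ with $T_i$
at $q_i$, for $i=1,2$. For arbitrary lines $\ell',\ell'',\ell'''\in|\ell|$ it contains
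$$
T_1+T_2+\ell'+\ell'' \ , \qquad \ell_1+m_1+\ell_2+m_2+\ell'+\ell'' \ , \qquad T_1+m_2+\ell'+\ell''+\ell''' \ .
$$
The first two types of members show that $q_1$ and $q_2$ are the only base points. A general member of the third type
is smooth at $q_1$, and by symmetry some member is smooth at $q_2$. Bertini's theorem completes the proof.
\end{proof}

Let $E\rightarrow Q$ be the double cover branched along $B$, and let $p_i\in E$ be the point over $q_i$. We define
$\Sigma$ to be the blowup of $E$ at $p_1$ and $p_2$, with exceptional curves $e_1$ and $e_2$, and we write
$\pi\colon\Sigma\rightarrow Q$ for the composite map. Since $K_Q+\frac{1}{2}B=-m$, the canonical class of $\Sigma$ is
$$
K=-\pi^*m+e_1+e_2 \ .
$$
The following three classes will be used throughout:
\begin{equation}\label{eq:classes}
\begin{split}
\Gamma &= \pi^*\ell \ , \\
A &= \Gamma-K=\pi^*(\ell+m)-e_1-e_2 \ , \\
\Phi &= \Gamma-2K=\pi^*(\ell+2m)-2e_1-2e_2 \ .
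\end{split}
\end{equation}
Note that $K+A=\Gamma$, $K+\Phi=A$ and $\Gamma+\Phi=2A$. From $K^2=K\cdot\Gamma=-2$ and $\Gamma^2=0$ we get
\begin{equation}\label{eq:int}
\Phi^2=K\cdot A=0 \ , \qquad K\cdot\Phi=A^2=A\cdot\Gamma=A\cdot\Phi=2 \ .
\end{equation}

\begin{prop}\label{p:surface}
The surface $\Sigma$ has the following properties.
\begin{enumerate}
\item It is rational, with $e(\Sigma)=14$ and $\sigma(\Sigma)=-10$. The class $\Gamma$ is primitive, and is the fiber
class of a fibration $\gamma\colon\Sigma\rightarrow\PP^1$ by rational curves. There are ten singular fibers, each
consisting of two $(-1)$-curves that meet transversally in one point.
\item The map $s(x)=x+(x\cdot K)K$ is an isometry of $H^2(\Sigma)$ with
$$
s(K)=-K \ , \qquad s(A)=A \ , \qquad s(\Gamma)=\Phi \ , \qquad s(\Phi)=\Gamma \ .
$$
\item The class $\Phi$ is primitive, and is the fiber class of a morphism $\varphi\colon\Sigma\rightarrow\PP^1$ with
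connected fibers of genus two.
\item The class $A$ is ample. It has two sections $a_1$, $a_2$ whose common zero scheme consists of two reduced points.
\end{enumerate}
\end{prop}
\begin{proof}
(1) The curve $B$ is smooth and ample, hence irreducible, and $B\cdot\ell=2$. So the preimage in $E$ of a line in
$|\ell|$ is a smooth rational curve if the line is transverse to $B$, and is a transverse pair of $(-1)$-curves if the
line is tangent to $B$. The line $\ell_i$ is transverse to $B$ at $q_i$, because $B$ is tangent to $T_i$ there.
Therefore $p_1$ and $p_2$ lie on distinct smooth fibers, and the fibers of $\gamma$ are as described. Contracting one
component of each singular fiber gives a Hirzebruch surface. Thus $\Sigma$ is rational, $\gamma$ has a section, and
$\Gamma$ is primitive. The remaining numbers follow from $K^2=-2$.

(2) As $K^2=-2$, the map $s$ is the reflection in $K$. Its values follow from~\eqref{eq:classes} and~\eqref{eq:int}.

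(3) Near $q_i$ choose coordinates $(x,y)$ with $B=\{y=0\}$, so that $E$ has coordinates $(x,w)$ with $y=w^2$. We see
that a smooth curve through $q_i$ pulls back to a curve of multiplicity $1$ at $p_i$ if it is transverse to $B$, and of
multiplicity $2$ if it is tangent to $B$. The curve $T_1$ is tangent to $B$ at $q_1$ and transverse to $B$ at $q_2$.
The line $m_2$ misses $q_1$ and is transverse to $B$ at $q_2$. Hence the pullback of $T_1+m_2$ to $E$ has multiplicity
exactly $2$ at both $p_1$ and $p_2$, and its strict transform lies in $|\Phi|$. The same holds for $T_2+m_1$. These two
strict transforms have no common component. Since $\Phi^2=0$, they are disjoint, and so they span a pencil without base
points. This defines $\varphi$.

The class $\Phi=s(\Gamma)$ is primitive because $\Gamma$ is. In the Stein factorization of $\varphi$ the intermediate
curve is rational, so $\Phi$ is divisible by the degree of the finite part. Hence the fibers are connected. Their genus is
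two because $K\cdot\Phi=2$.

(4) The class $2A=\Gamma+\Phi$ is nef, and $A^2>0$. An irreducible curve $C$ with $A\cdot C=0$ would satisfy
$\Gamma\cdot C=\Phi\cdot C=0$, and so $K\cdot C=0$. It would be a component of a fiber of $\gamma$, but $K$ is negative
on all such components. So $A$ is ample by the Nakai--Moishezon criterion.

Let $\tilde T_i\subset\Sigma$ be the strict transform of the pullback of $T_i$. By the multiplicities found above,
$\tilde T_i+e_i=\pi^*T_i-e_1-e_2$ is the divisor of a section $a_i$ of $A$. The two divisors have no common component.
They meet in a point of $\tilde T_1\cap e_2$ and in a point of $\tilde T_2\cap e_1$. As $A^2=2$, there are no further
intersections, and these two are transverse.
\end{proof}

\begin{rem}
Pencils of curves of genus two on rational surfaces are studied systematically by Kitagawa~\cite{Kit}. We do not claim
that the fibration $\varphi$ is new; what matters here is its relation to $\gamma$ through $s$.
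\end{rem}

\subsection{Two pencils}

For $n\geq 2$ we consider the ample classes
$$
L_n=A+n\Gamma \qquad \textrm{and} \qquad L_n^*=s(L_n)=A+n\Phi \ .
$$
By~\eqref{eq:int} they satisfy
\begin{equation}\label{eq:L}
L_n^2=(L_n^*)^2=4n+2 \ , \qquad K\cdot L_n=-2n \ , \qquad K\cdot L_n^*=2n \ .
\end{equation}

\begin{lem}\label{l:pencils}
Each of $|L_n|$ and $|L_n^*|$ contains a pencil whose base scheme consists of $4n+2$ reduced points. The pencil in
$|L_n|$ can be chosen so that none of its members contains a component of a fiber of $\gamma$.
\end{lem}
\begin{proof}
We have $L_n-\Gamma=K+\left(2A+(n-2)\Gamma\right)$, and the class in parentheses is ample. By Kodaira vanishing, the
restriction map $H^0(\Sigma,L_n)\rightarrow H^0(G,L_n\vert_G)$ is surjective for every fiber $G$ of $\gamma$. The
degree of $L_n$ is $2$ on a smooth fiber, and is $1$ on each component of a singular fiber. In both cases $L_n\vert_G$
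is globally generated, so $|L_n|$ has no base points. Thus two general members meet transversally, in $4n+2$ points.

The same surjectivity shows that containing a given smooth fiber is a condition of codimension $3$ in $|L_n|$, and that
containing a given component of a singular fiber is a condition of codimension $2$. The smooth fibers depend on one
parameter, and there are finitely many singular fibers. So the members containing a component of some fiber form a set
of codimension at least $2$, which a general pencil avoids.

For $L_n^*$ we use the subsystem given by the sections $u_1a_1+u_2a_2$, with $u_1,u_2\in\varphi^*H^0(\PP^1,\OO(n))$.
Its base scheme is the zero scheme of $a_1$ and $a_2$, which consists of two reduced points. After blowing up these
points we obtain a system without base points and with self-intersection $4n$. Two general members of it meet
transversally in $4n$ points, none of which lies on the exceptional curves. The corresponding curves on $\Sigma$
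meet in exactly $4n+2$ distinct points. Since $(L_n^*)^2=4n+2$, all these intersections are transverse.
\end{proof}

We fix such pencils, and denote by $S_n$ and $S_n^*$ their total spaces in $\Sigma\times\PP^1$. These are the blowups of
$\Sigma$ at the respective base points. They are fibered over $\PP^1$, with fiber classes
\begin{equation}\label{eq:fibers}
L_n-\sum_{j=1}^{4n+2}E_j \qquad \textrm{and} \qquad L_n^*-\sum_{j=1}^{4n+2}E_j^* \ ,
\end{equation}
where $E_j$ and $E_j^*$ are the exceptional curves. The fibers are connected because $L_n$ and $L_n^*$ are ample, and the
fiber classes are primitive because the exceptional curves are sections.

\section{The topology of fiber products}\label{s:fiber}

By a \emph{fibered surface} we mean a simply connected projective surface $S$ together with a morphism
$S\rightarrow\PP^1$ that has connected fibers and a primitive fiber class $f\in H^2(S)$. We write $F$ for a smooth
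fiber, and $f^{\perp}\subset H_2(S)$ for the subgroup on which $f$ vanishes. Two fibered surfaces will be called
\emph{isometric} if there is an isometry of their intersection lattices taking one fiber class to the other. The genus of
the fiber is not required to be the same.

\subsection{The complement of a fiber}

Let $\Delta\subset\PP^1$ be a closed disk containing all critical values of $S\rightarrow\PP^1$ in its interior, and
let $S^{\circ}$ be its preimage. A smooth trivialization over the complementary disk gives
$S=S^{\circ}\cup (D^2\times F)$ and $\partial S^{\circ}=S^1\times F$. Let $\mu$ be the loop $S^1\times\{pt\}$. The
following lemma is standard; for the argument about fundamental groups compare~\cite{Xiao}.

\begin{lem}\label{l:complement}
The manifold $S^{\circ}$ is simply connected. There is an exact sequence
$$
0\longrightarrow H_1(F)\longrightarrow H_2(S^{\circ})\longrightarrow f^{\perp}\longrightarrow 0 \ ,
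$$
in which $\alpha\in H_1(F)$ is mapped to $\mu\times\alpha$.
\end{lem}
\begin{proof}
By excision, $H_k(S,S^{\circ})=H_{k-2}(F)$. As $H_1(S)=H_3(S)=0$, the homology sequence of the pair reads
$$
0\longrightarrow H_1(F)\longrightarrow H_2(S^{\circ})\longrightarrow H_2(S)\stackrel{f}{\longrightarrow}\Z
\longrightarrow H_1(S^{\circ})\longrightarrow 0 \ .
$$
Evaluation of $f$ is surjective because $f$ is primitive. This gives the exact sequence, and $H_1(S^{\circ})=0$.

Removing the singular fibers from $S^{\circ}$ leaves a fiber bundle over a punctured disk. Putting them back kills
the meridians of their components. It follows that the image of $\pi_1(F)$ in $\pi_1(S^{\circ})$ is normal, and that
the quotient is generated by loops $\lambda_i$ around the critical values, subject to $\lambda_i^k=1$ whenever $k$ is
the multiplicity of a component of the $i$th singular fiber. The greatest common divisor of these multiplicities divides
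$f$, and so equals $1$. Hence $\pi_1(F)$ surjects onto $\pi_1(S^{\circ})$. Since $\mu$ commutes with $\pi_1(F)$, it
is central in $\pi_1(S^{\circ})$. The quotient by $\mu$ is $\pi_1(S)=1$. Thus $\pi_1(S^{\circ})$ is cyclic, and it
is trivial because $H_1(S^{\circ})=0$.
\end{proof}

\subsection{The cohomology ring and the characteristic classes}

Let $S$ and $S'$ be fibered surfaces whose sets of critical values are disjoint. This can always be arranged by
composing one of the fibrations with an automorphism of $\PP^1$. Over each point of $\PP^1$ one of the two
fibrations is then a submersion, so the fiber product
$$
Y=S\times_{\PP^1}S'\subset S\times S'
$$
is a smooth divisor. It is the preimage of the diagonal of $\PP^1\times\PP^1$, and its class is $f+f'$. For
$x\in H^2(S)$ and $x'\in H^2(S')$ we write $x+x'$ for the sum of their pullbacks to $Y$.

\begin{prop}\label{p:fiber}
The threefold $Y$ is simply connected and has torsion-free homology. Pullback induces an isomorphism
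\begin{equation}\label{eq:H2}
H^2(Y)\cong\left(H^2(S)\oplus H^2(S')\right)/\,\Z\,(f,-f') \ ,
\end{equation}
and we have
\begin{align}
(x+x')^3 &= 3x^2\,(x'\cdot f')+3x'^2\,(x\cdot f) \ , \label{eq:cubic}\\
p_1(Y)\cdot(x+x') &= 3\sigma(S)\,(x'\cdot f')+3\sigma(S')\,(x\cdot f) \ , \label{eq:p1}\\
w_2(Y) &= w_2(S)+w_2(S') \ , \label{eq:w2}\\
K_Y &= (K_S+f)+(K_{S'}+f') \ , \label{eq:K}\\
e(Y) &= e(S)e(F')+e(S')e(F)-2e(F)e(F') \ . \label{eq:Euler}
\end{align}
\end{prop}
\begin{proof}
Cut $\PP^1$ along a circle into two disks, one containing the critical values of $S$ and the other those of $S'$. Over
each disk one of the two fibrations is smoothly trivial. This gives a decomposition
$$
Y=(S^{\circ}\times F')\cup_W(F\times S'^{\circ}) \ , \qquad W=S^1\times F\times F' \ .
$$
Since $e(W)=0$ and $e(S^{\circ})=e(S)-e(F)$, we obtain~\eqref{eq:Euler}. By Lemma~\ref{l:complement}, the fundamental
groups of the two pieces are $\pi_1(F')$ and $\pi_1(F)$. Each of them comes from $W$ and dies in the other piece. So $Y$
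is simply connected by the Seifert--van Kampen theorem.

Next consider the Mayer--Vietoris sequence
$$
H_2(W)\stackrel{\iota}{\longrightarrow} H_2(S^{\circ}\times F')\oplus H_2(F\times S'^{\circ})\longrightarrow H_2(Y)
\longrightarrow H_1(W)\longrightarrow H_1(F')\oplus H_1(F) \ .
$$
The kernel of the last map is $\Z\mu$. By naturality with respect to $Y\rightarrow\PP^1$, the resulting surjection
$H_2(Y)\rightarrow\Z\mu$ is the degree over $\PP^1$. By the K\"unneth formula the target of $\iota$ is
$$
\left(H_2(S^{\circ})\oplus\Z[F']\right)\oplus\left(\Z[F]\oplus H_2(S'^{\circ})\right) \ .
$$
The group $H_2(W)$ is generated by $[F]$, $[F']$, and the classes $\mu\times\alpha$, $\mu\times\alpha'$ and
$\alpha\times\alpha'$, with $\alpha\in H_1(F)$ and $\alpha'\in H_1(F')$. In the cokernel of $\iota$, the relations
coming from $[F]$ and $[F']$ eliminate the summands $\Z[F]$ and $\Z[F']$. The class $\alpha\times\alpha'$ maps to zero.
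The class $\mu\times\alpha$ maps to $\mu\times\alpha\in H_2(S^{\circ})$ in the first piece, and to zero in the
second; similarly for $\mu\times\alpha'$. By Lemma~\ref{l:complement} the cokernel of $\iota$ is therefore
$f^{\perp}\oplus f'^{\perp}$, and we have an exact sequence
$$
0\longrightarrow f^{\perp}\oplus f'^{\perp}\longrightarrow H_2(Y)\longrightarrow\Z\longrightarrow 0 \ .
$$
The two projections map $H_2(Y)$ to the lattice
$$
\Lambda=\left\{(\beta,\beta')\in H_2(S)\oplus H_2(S') \ \vert \ f(\beta)=f'(\beta')\right\} \ .
$$
This lattice is also an extension of $\Z$ by $f^{\perp}\oplus f'^{\perp}$, and the map $H_2(Y)\rightarrow\Lambda$ is
the identity on the subgroup and on the quotient. Hence it is an isomorphism. Dualizing gives~\eqref{eq:H2}. As $Y$ is
simply connected and $H_2(Y)$ is free, Poincar\'e duality and the universal coefficient theorem show that all homology
groups are free.

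Formula~\eqref{eq:cubic} is the evaluation of $(x+x')^3(f+f')$ on $S\times S'$, and~\eqref{eq:K} is the adjunction
formula. On $Y$ we have $f=f'$ and $f^2=0$. So the normal bundle has first Chern class $2f$, and its classes $w_2$ and $p_1$
vanish. Hence $w_2(Y)$ and $p_1(Y)$ are the restrictions of the corresponding classes of $S\times S'$. This
gives~\eqref{eq:w2}, and~\eqref{eq:p1} follows from the signature theorem $p_1(S)=3\sigma(S)$.
\end{proof}

We use the following classification theorem of Wall~\cite{Wall66} and Jupp~\cite{Jupp}; see also~\cite[Section~1]{OV}.
\emph{Two closed simply connected oriented smooth six-manifolds with torsion-free homology are orientation-preservingly
diffeomorphic if and only if they have the same third Betti number, and there is an isomorphism between their second
cohomology groups that preserves the cubic form, the class $w_2$, and the linear form defined by $p_1$.}

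\begin{cor}\label{c:diffeo}
Let $Y_1=S_1\times_{\PP^1}S_1'$ and $Y_2=S_2\times_{\PP^1}S_2'$ be as above. Suppose that $S_1$ is isometric to $S_2$,
that $S_1'$ is isometric to $S_2'$, and that $e(Y_1)-e(Y_2)=2k\geq 0$. Then $Y_2$ is orientation-preservingly
diffeomorphic to the connected sum of $Y_1$ with $k$ copies of $S^3\times S^3$.
\end{cor}
\begin{proof}
An isometry of intersection lattices preserves the signature. It also preserves $w_2$, which for a simply connected
surface is characterized by $w_2\cdot x\equiv x^2\pmod 2$. By~\eqref{eq:H2}--\eqref{eq:w2}, the two isometries
induce an isomorphism $H^2(Y_1)\rightarrow H^2(Y_2)$ preserving the cubic form, $w_2$ and $p_1$. Since
$e=2+2b_2-b_3$, we have $b_3(Y_2)=b_3(Y_1)+2k$. Connected sum with $S^3\times S^3$ raises $b_3$ by $2$ and leaves
the other invariants unchanged. So the classification theorem applies.
\end{proof}

\section{The threefolds $X_n$ and $R_n$}\label{s:three}

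Section~\ref{s:surface} provides four fibered surfaces, namely $(\Sigma,\varphi)$, $(\Sigma,\gamma)$, $S_n$ and
$S_n^*$. After making the critical values disjoint, we define
$$
X_n=(\Sigma,\varphi)\times_{\PP^1}S_n \qquad \textrm{and} \qquad R_n=(\Sigma,\gamma)\times_{\PP^1}S_n^* \ .
$$
Since $S_n\subset\Sigma\times\PP^1$ is the total space of a pencil, $X_n$ can be identified with the set of
$(x,y)\in\Sigma\times\Sigma$ for which $y$ lies on the member of the pencil with parameter $\varphi(x)$. This is a
hypersurface whose class is $\Phi$ on the first factor and $L_n$ on the second. In the same way, $R_n$ is a
hypersurface with class $\Gamma$ on the first factor and $L_n^*$ on the second.

\begin{prop}\label{p:types}
For every $n\geq 2$, the threefold $R_n$ is rational, and the canonical bundle of $X_n$ is ample.
\end{prop}
\begin{proof}
The fibration $\gamma$ is birational over $\PP^1$ to the trivial $\PP^1$-bundle. So $R_n$ is birational to
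$\PP^1\times S_n^*$, and $S_n^*$ is a rational surface.

By adjunction, the canonical class of $X_n\subset\Sigma\times\Sigma$ is the restriction of the class that is
$K+\Phi=A$ on the first factor and $K+L_n=(n+1)\Gamma$ on the second. Thus it is the pullback of the ample bundle
$A\boxtimes\OO(n+1)$ under
$$
X_n\longrightarrow\Sigma\times\PP^1 \ , \qquad (x,y)\longmapsto(x,\gamma(y)) \ .
$$
The fiber of this map over $(x,t)$ is the intersection of $\gamma^{-1}(t)$ with a member of the pencil. By
Lemma~\ref{l:pencils} all these intersections are finite. So the map is finite, and $K_{X_n}$ is ample.
\end{proof}

\begin{prop}\label{p:isometric}
The fibered surfaces $(\Sigma,\varphi)$ and $(\Sigma,\gamma)$ are isometric, and so are $S_n$ and $S_n^*$.
\end{prop}
\begin{proof}
The first isometry is $s$. For the second one extend $s$ by $E_j\mapsto E_j^*$. Since $s(L_n)=L_n^*$, this maps the
first class in~\eqref{eq:fibers} to the second.
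\end{proof}

\section{Chern numbers and diffeomorphism types}\label{s:Chern}

The ring automorphism $s\otimes s$ of $H^*(\Sigma\times\Sigma)$ takes the class of $X_n$ to that of $R_n$, and
reverses the canonical classes of both factors. We can therefore treat the two threefolds together, with a sign
that records whether the tangent or the cotangent bundle of $\Sigma$ enters the calculation.

\begin{thm}\label{t:Chern}
Put $\eps=1$ for $X_n$ and $\eps=-1$ for $R_n$. Then the Chern numbers are
\begin{align}
c_1^3 &= 72n+12-(84n+24)\,\eps \ , \label{eq:c13}\\
c_1c_2 &= -24(n+1)-24(n+2)\,\eps \ , \label{eq:c1c2}\\
c_3 &= -48n-28+4(n-10)\,\eps \ . \label{eq:c3}
\end{align}
\end{thm}
\begin{proof}
Write the threefold as $S\times_{\PP^1}S'$ with $S=\Sigma$. The fiber class $f$ is $\Phi$ or $\Gamma$, and $S'$ is the
total space of a pencil in $|L|$, with $L=L_n$ or $L=L_n^*$. By~\eqref{eq:int} and~\eqref{eq:L},
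$$
K\cdot f=2\eps \ , \qquad K\cdot L=-2n\eps \ , \qquad L^2=4n+2 \ .
$$
Let $a=K_S+f$ and $a'=K_{S'}+f'$. The class $a'$ is the pullback of $K+L$ from $\Sigma$. Hence
$$
a^2=4\eps-2 \ , \qquad a\cdot f=2\eps \ , \qquad a'^2=4n(1-\eps) \ , \qquad a'\cdot f'=4n+2-2n\eps \ .
$$
We also have
$$
e(S)=14 \ , \qquad \sigma(S)=-10 \ , \qquad e(S')=4n+16 \ , \qquad \sigma(S')=-4n-12 \ .
$$
By~\eqref{eq:K} and~\eqref{eq:cubic}, and using $\eps^2=1$,
$$
c_1^3=-3\left((4\eps-2)(4n+2-2n\eps)+8n\eps(1-\eps)\right)=72n+12-(84n+24)\eps \ .
$$
By~\eqref{eq:p1},
$$
c_1p_1=30(4n+2-2n\eps)+6\eps(4n+12)=120n+60-(36n-72)\eps \ ,
$$
and now~\eqref{eq:c1c2} follows from $c_1p_1=c_1^3-2c_1c_2$. Finally, adjunction gives $e(F)=-a\cdot f$ and
$e(F')=-a'\cdot f'$. Substituting into~\eqref{eq:Euler} we find
$$
c_3=-(14+4\eps)(4n+2-2n\eps)-2\eps(4n+16)=-48n-28+4(n-10)\eps \ . \qedhere
$$
\end{proof}

Two independent checks are available. For $\eps=-1$ formula~\eqref{eq:c1c2} gives $c_1c_2=24$, as Riemann--Roch
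requires of a rational threefold. For $\eps=1$ the finite map $X_n\rightarrow\Sigma\times\PP^1$ has degree
$L_n\cdot\Gamma=2$, so that $K_{X_n}^3=2\cdot 3A^2(n+1)=12(n+1)$, in agreement with~\eqref{eq:c13}.

\subsection{The case $n=10$}

By~\eqref{eq:c3} we have $e(X_n)-e(R_n)=8(n-10)$. Corollary~\ref{c:diffeo} and Proposition~\ref{p:isometric} show that,
for every $n\geq 10$,
$$
R_n \ \cong \ X_n\,\#\,4(n-10)\,(S^3\times S^3)
$$
as oriented smooth manifolds. Taking $n=10$ and using Proposition~\ref{p:types}, we obtain the main result.

\begin{thm}\label{t:main}
The rational threefold $R_{10}$ is orientation-preservingly diffeomorphic to the threefold $X_{10}$, whose canonical
bundle is ample.
\end{thm}

\begin{cor}
For simply connected projective threefolds, neither being uniruled nor being of general type is determined by the
underlying oriented smooth manifold. There is a rational threefold whose underlying manifold admits a
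K\"ahler--Einstein structure of negative scalar curvature.
\end{cor}

By~\eqref{eq:H2} the common underlying manifold has $b_2=12+54-1=65$. Its Euler number is $-508$, so $b_3=640$. For both
complex structures $H^2$ is generated by algebraic classes, so $h^{2,0}=0$ and $c_1c_2=24(1-h^{3,0})$. Together with
Theorem~\ref{t:Chern} this gives all the entries in Figure~\ref{table}.

\subsection{Higher dimensions}

\begin{thm}\label{t:all}
There exist a rational projective variety and a canonically polarized variety, both of dimension $d\geq 1$, that are
diffeomorphic to each other, if and only if $d\geq 3$.
\end{thm}
\begin{proof}
For $d=1$ the genus is a topological invariant. For $d=2$ we quote~\cite{FQ}: a complex surface diffeomorphic to a
rational surface is rational.

By~\cite{Barlow,CL} there is a simply connected surface $Z$ with ample canonical bundle that has the same intersection
form as the blowup $P$ of $\PP^2$ in eight points. By Wall's theorem~\cite{Wall64}, $Z$ and $P$ are $h$-cobordant. The
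product of an $h$-cobordism with a closed manifold is again an $h$-cobordism. So, by Smale's theorem~\cite{Smale},
$Z\times M$ is diffeomorphic to $P\times M$ for every closed simply connected manifold $M$ of positive dimension.

For $d=2k\geq 4$, replacing one factor at a time shows that $Z^k$ is diffeomorphic to $P^k$. These are the examples
of~\cite{CL}. For $d=2k+3$, the same argument together with Theorem~\ref{t:main} shows that the canonically polarized
variety $X_{10}\times Z^k$ is diffeomorphic to the rational variety $R_{10}\times P^k$.
\end{proof}

\section{Final remarks}\label{s:final}

The diffeomorphism in Theorem~\ref{t:main} does not come from a diffeomorphism of the surface $\Sigma$. Indeed, $s$ is
not induced by any diffeomorphism: $\Gamma$ is represented by an embedded sphere, while $\Phi$ is represented by a
holomorphic curve of genus two, which minimizes the genus in its homology class by~\cite{OS}. So the smooth structure of
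$\Sigma$ remembers the genera of the two fibrations. By Proposition~\ref{p:fiber}, the smooth structure of a fiber
product retains only one combination of the genera of its two factors, the one appearing in~\eqref{eq:Euler}. These
genera are $2$ and $12$ for $X_{10}$, and $0$ and $32$ for $R_{10}$. The first pair makes the canonical class positive,
and the second makes the threefold rational.

The Chern numbers in Figure~\ref{table} also show that a K\"ahler form of $X_{10}$ cannot be deformed through symplectic
forms to the pullback of a K\"ahler form of $R_{10}$, whichever diffeomorphism is used. Thus the example is consistent
with the symplectic invariance of uniruledness.

Finally, our six-manifold has no Fano structure, because Fano threefolds have $b_2\leq 10$ by the classification of Mori
and Mukai~\cite{MM}. The stronger question mentioned in~\cite{Li}, whether a Fano manifold of odd dimension can be
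diffeomorphic to a canonically polarized one, is not answered here.

\end{document}
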